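\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diver}{div}

\title{An exponentially convergent energy-stable integrator for the Navier--Stokes equations with bounded vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An explicit integrator is constructed for the periodic Navier--Stokes and Euler equations in two and three dimensions, assuming only that the vorticity is bounded. The kinetic energy decays, and the error is $O(e^{-c/\tau})$ in the step size $\tau$, uniformly in the viscosity. With Fourier cutoff $M$, the method takes $O(\log M)$ steps. The best possible resolution in time is also determined. In two dimensions, $n$ parameters describe a particle path with error $\exp(-c\sqrt n)$, uniformly in the viscosity. For the Euler equations this rate is optimal, and the method attains it. Particle paths are shown to be of Gevrey class $2$, and for generic continuous vorticity this index cannot be lowered. In particular, particle paths of Yudovich solutions need not be analytic, which answers a question recorded by Khesin, Misio\l ek, and Shnirelman.
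\end{abstract}

\section{Introduction}

We study the time discretization of
\begin{equation}\label{eq:NS}
\left\{
\begin{aligned}
\partial_tu+u\cdot\nabla u-\mu\Delta u+\nabla p&=0&&\text{in }\T^d\times(0,T],\\
\nabla\cdot u&=0&&\text{in }\T^d\times(0,T],\\
u(0)&=u_0&&\text{in }\T^d,
\end{aligned}
\right.
\end{equation}
where $\T^d=(\R/2\pi\mathbb Z)^d$, $d\in\{2,3\}$, and $\mu\ge0$. The case $\mu=0$ gives the Euler equations. After a Galilean change of frame, $u$ has mean zero. We write $\omega=\curl u$.

Low-regularity integrators \cite{RS} seek high accuracy from few derivatives. For \eqref{eq:NS}, Li, Ma, and Schratz \cite{LMS} obtained first-order convergence, with energy decay and a constant independent of $\mu$, for solutions in $W^{1,\infty}\cap W^{2,p}$. Ma \cite{Ma} recently reached second order for solutions in $H^4$; see also \cite{CLW}. In these results the velocity is Lipschitz, and a higher order is paid for with more derivatives. This raises two questions. How far can the regularity be lowered, and what accuracy in time is possible at the lowest level?

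The natural lowest level is bounded vorticity. In two dimensions it is the class of Yudovich \cite{Yud}, in which \eqref{eq:NS} is globally well posed uniformly in $\mu$ \cite{Chemin}. For vorticity in $L^p$ with $p<\infty$, uniqueness fails for the forced Euler equations \cite{Vishik}. In three dimensions, $\norm\omega_{L^\infty}$ is the quantity that controls breakdown \cite{BKM}. The velocity is then only log-Lipschitz and need not belong to $H^s$ for any $s>1$. Convergence of particle, Galerkin, and spectral viscosity methods for such or rougher planar flows is proved in \cite{BrC,LX,LM}. We know of no error estimate of high order in time in this class.

A related issue is the regularity of particle paths. For Euler flows of class $C^{1,\alpha}$ the paths are analytic in time \cite{Gamblin,Serfati,Shn,ZF,CVW}. The Cauchy--Lagrangian method \cite{PZF} exploits this fact; for semi-Lagrangian methods with viscosity see \cite{CKV}. For Yudovich solutions the paths are known to be of Gevrey class $3$ \cite{Gamblin,Sueur}, and it is asked in \cite[Section~6.1]{KMS} whether they are analytic. Viscosity-independent estimates of finite order for paths of H\"older flows are given in \cite{Chang}.

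We address both issues. Assume that $\norm{\omega}_{L^\infty((0,T)\times\T^d)}\le1$. In two dimensions this is a condition on the initial datum only. For an explicit method with cutoff $M$ and steps of size at least $\tau=c_0/\log M$, Theorems~\ref{thm:energy} and \ref{thm:error} give energy decay and
\[
 \max_{t_n\le T}\norm{u^n-u(t_n)}_{L^2}\le C(1+T)M^{-\beta}\log M\le C_Te^{-c_T/\tau},
 \qquad \beta=e^{-C_1T},
\]
for all $\mu\ge0$. The exponent $\beta$ has the form familiar from Yudovich's stability estimate. The number of stages in a step grows with $M$, but for $\mu\le1$ the whole computation uses only $O(\log^3M)$ time nodes. The error therefore decays faster than every power of the number of nodes.

Theorem~\ref{thm:gevrey} shows that particle paths are of Gevrey class $2$ uniformly in $\mu$. Theorem~\ref{thm:optimal} is the matching lower bound. For planar Euler flows, the smallest worst-case error with which a path can be described by $n$ parameters lies between $e^{-C\sqrt n}$ and $Ce^{-c\sqrt n}$, and our method attains this rate. As a consequence, the Gevrey index $2$ is sharp and the question in \cite{KMS} has a negative answer.

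Each step solves the Lagrangian form of \eqref{eq:NS} by iteration in the Besov space $B^{1/\log M}_{\infty,\infty}$. In this space band-limited bounded vorticity has bounded norm, singular integrals and heat maximal regularity cost nothing, and a product costs one factor $\log M$. The absence of derivative loss in Lagrangian variables goes back to \cite{EM}. Their combination with maximal regularity follows \cite{DM}, and geometric meshes for initial layers follow \cite{SS}. The lower bound uses the hyperbolic flow of Bahouri and Chemin \cite{BC}, with the strain estimate of \cite{KS,Zlatos}. This flow carries a weak vortex filament past a marked particle, and the filament imprints a prescribed signal on its path.

Section~\ref{sec:method} describes the method and states the results. Section~\ref{sec:error} contains the error analysis. Section~\ref{sec:paths} treats the particle paths, and Section~\ref{sec:lower} proves the lower bound.

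\section{The numerical method and main results}\label{sec:method}

Constants $C,c$ are absolute, and $C_T,c_T$ depend only on $T$. None depends on $\mu$ or $M$. The $L^p$ norms are normalized by the volume of $\T^d$, and $\PP$ is the Leray projection. Repeated indices are summed.

\subsection{Lagrangian form of one step}

Let $w$ be a smooth mean-zero solution of \eqref{eq:NS} with $w(0)=U$, pressure $p$, and flow map $X(t,a)=a+Y(t,a)$. Put
\begin{equation}\label{eq:variables}
 v=w\circ X,\quad P=(\nabla p)\circ X,\quad Y=\int_0^tv\dd s,\quad
 A=\operatorname{cof}(I+\nabla Y),\quad E=A-I.
\end{equation}
Since $X$ preserves volume, $v$ and $P$ have mean zero, $(\partial_if)\circ X=A_{ik}\partial_k(f\circ X)$, and $\partial_kA_{ik}=0$. The momentum equation becomes
\begin{equation}\label{eq:G}
 \partial_tv-\mu\Delta v=\mu\,\partial_kG_k-P,\qquad G_k=(A^{\mathsf T}A-I)_{kl}\,\partial_lv .
\end{equation}
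The matrix $A_{ik}\partial_kP_j=(\partial_i\partial_jp)\circ X$ is symmetric, and its trace is $-(\partial_iw_l\,\partial_lw_i)\circ X$. Inserting this into $\Delta P_j=\partial_i(\partial_iP_j-\partial_jP_i)+\partial_j\partial_iP_i$ gives $P=H$, where
\begin{equation}\label{eq:H}
 H_j=\Delta^{-1}\Bigl[\partial_i\bigl(E_{jk}\partial_kP_i-E_{ik}\partial_kP_j\bigr)
 -\partial_j\bigl(E_{ik}\partial_kP_i+A_{ik}\partial_kv_l\,A_{lm}\partial_mv_i\bigr)\Bigr].
\end{equation}
For an arbitrary mean-zero pair $z=(v,P)$, define $Y,A,E$ by \eqref{eq:variables}, and set $\mathcal N(z)=(G,H)$. Let
\[
 z_0=(e^{\mu t\Delta}U,0),\qquad
 \mathcal L(G,H)=\Bigl(\int_0^te^{\mu(t-s)\Delta}(\mu\,\partial_kG_k-H)\dd s,\ H\Bigr).
\]
The exact solution then satisfies
\begin{equation}\label{eq:fixed}
 z=z_0+\mathcal L\mathcal N(z).
\end{equation}

\subsection{The fully discrete method}

For real $M\ge3$, let $X_M$ be the space of real, divergence-free, mean-zero trigonometric polynomials with frequencies $|k|_\infty<M$. Let $\Pi_M$ be the $L^2$ projection onto $X_M$, and set
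\[
 J=\log M,\qquad q=\lceil15J\rceil,\qquad K=\lceil28MJ\rceil .
\]
Fix a smooth radial function $\chi$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. We write $\chi_K$ for the Fourier multiplier $\chi(k/K)$.

Given a step size $\tau$, let $\ell\ge0$ be the least integer with $2^{-\ell}\mu\tau K^2\le1/4$. Divide $[0,\tau]$ at the points $2^{-i}\tau$, $1\le i\le\ell$. On a subinterval with midpoint $m$ and half-length $h$, write $t=m+h\cos\theta$ and define the de la Vall\'ee Poussin operator
\[
 \mathcal If(t)=\frac1{4q}\sum_{i=1}^{4q}f(m+h\cos\theta_i)\,(2F_{2q}-F_q)(\theta-\theta_i),
 \qquad\theta_i=\frac{(2i-1)\pi}{4q}.
\]
Here $F_n(\theta)=\sum_{|k|<n}(1-|k|/n)e^{\mathrm ik\theta}\ge0$. The function $\mathcal If$ is a polynomial in $t$ of degree less than $2q$, computed from $2q$ distinct nodes. The quadrature is exact for trigonometric degree less than $4q$. Hence $\mathcal I$ reproduces polynomials of degree at most $q$, and $\sup_t\norm{\mathcal If}\le3\sup_t\norm f$ in any norm.

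For $U\in X_M$, the step map $\mathcal M_{\tau,M}(U)\in X_M$ is computed by
\begin{subequations}\label{eq:step}
\begin{align}
 z^{(0)}&=0,\qquad z^{(m+1)}=z_0+\mathcal L\,\mathcal I\chi_K\mathcal N(z^{(m)}),\quad0\le m<q,\label{eq:sweep}\\
 b_k&=K^{-d}\sum_{a\in\mathcal G}v^{(q)}(\tau,a)\,e^{-\mathrm ik\cdot(a+Y^{(q)}(\tau,a))},\quad|k|_\infty<M,\label{eq:remap}\\
 \mathcal M_{\tau,M}(U)&=\Pi_M\sum_{|k|_\infty<M}b_ke^{\mathrm ik\cdot x}.
\end{align}
\end{subequations}
Here $\mathcal G$ is the uniform grid with $K^d$ points. In \eqref{eq:sweep}, $\mathcal N$ is needed only at the time nodes, and the time integrals are evaluated exactly for each Fourier mode.

Let $\mathcal F_M$ be $1-1/M$ times convolution with the tensor-product Jackson kernel. This kernel is a nonnegative trigonometric polynomial of mean one, with frequencies $|k|_\infty<M$ and first absolute moment at most $C/M$ \cite[Chapter~7]{DL}. Thus, for mean-zero $f$ and $1\le p\le\infty$,
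\begin{equation}\label{eq:filter}
 \norm{\mathcal F_Mf}_{L^p}\le(1-M^{-1})\norm f_{L^p},\qquad
 \norm{f-\mathcal F_Mf}_{L^p}\le CM^{-1}\norm{\nabla f}_{L^p}.
\end{equation}
The method is
\begin{equation}\label{eq:scheme}
 u^0=\mathcal F_Mu_0,\qquad u^{n+1}=\mathcal F_{M_{n+1}}\mathcal M_{\tau_n,M_n}(u^n),
\end{equation}
with $t_0=0$, $t_{n+1}=t_n+\tau_n$, and
\[
 \tau_n=\frac{c_0}{\log M_n},\qquad
 M_n=\begin{cases}M,&d=2,\\ \Lambda^{-n}M,&d=3.\end{cases}
\]
The absolute constants $c_0\le1$ and $\Lambda\ge2$ are fixed in Section~\ref{sec:error}. In three dimensions the decreasing cutoff takes the place of the maximum principle for the vorticity.

\subsection{Energy decay and convergence}

We assume that $u\in C([0,T];L^2)$ is a mean-zero solution of \eqref{eq:NS} with
\begin{equation}\label{eq:assumption}
 \sup_{0\le t\le T}\norm{\omega(t)}_{L^\infty}\le1 .
\end{equation}
For $d=2$ this holds whenever $\norm{\omega_0}_{L^\infty}\le1$. For $d=3$ it is a hypothesis on the solution. A general bound $R$ is reduced to \eqref{eq:assumption} by replacing $(u,t,\mu)$ with $(u/R,Rt,\mu/R)$. Below, $C_1$ and $M_0$ are absolute constants and $\beta=e^{-C_1T}$.

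\begin{theorem}[Discrete energy decay]\label{thm:energy}
Let $d=2,3$ and $\mu\ge0$. Assume \eqref{eq:assumption} and $M^\beta\ge M_0$. Then, for $t_{n+1}\le T$,
\[
 \norm{u^{n+1}}_{L^2}\le\norm{u^n}_{L^2}.
\]
If $d=2$, then also $\norm{\curl u^{n+1}}_{L^p}\le\norm{\curl u^n}_{L^p}$ for all $1\le p\le\infty$.
\end{theorem}

\begin{theorem}[Error estimate]\label{thm:error}
Under the same assumptions,
\begin{equation}\label{eq:error}
 \max_{t_n\le T}\norm{u^n-u(t_n)}_{L^2}\le C(1+T)M^{-\beta}\log M .
\end{equation}
There are at most $CT\log M$ steps in $[0,T]$. If $\mu\le1$, they use $O(T\log^3M)$ time nodes, and $O(TM^d\log^{d+5}M)$ arithmetic operations and evaluations of elementary functions. If $\mu\le(M\log M)^{-2}$, they use $O(T\log^2M)$ time nodes.
\end{theorem}

\subsection{Optimal resolution in time}

A particle path is a solution of $x'(t)=u(t,x(t))$, lifted to $\R^d$. Since $u$ is log-Lipschitz, it is determined by $x(0)$.

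\begin{theorem}[Gevrey regularity]\label{thm:gevrey}
Let $d=2,3$ and $\mu\ge0$, and assume \eqref{eq:assumption}. Every particle path is smooth on $(0,T]$, and
\begin{equation}\label{eq:gevrey}
 |x^{(n)}(t)|\le C^n\,n!\,(n+t^{-1})^n,\qquad n\ge1 .
\end{equation}
If $d=2$ and $\mu=0$, then $|x^{(n)}(t)|\le C^n(n!)^2$ for all real $t$.
\end{theorem}

Now let $d=2$. Let $\mathcal Y$ be the set of mean-zero $\omega_0$ with $\norm{\omega_0}_{L^\infty}\le1$, and let $x(\cdot\,;\omega_0)$ be the path with $x(0)=0$. Following \cite{DHM}, define
\[
 \delta_n(\mu,T)=\inf_{\mathcal E,\mathcal D}\ \sup_{\omega_0\in\mathcal Y}\ \sup_{0\le t\le T}
 \bigl|x(t;\omega_0)-\mathcal D(\mathcal E(\omega_0))(t)\bigr| .
\]
Here $\mathcal E:\mathcal Y\to\R^n$ is any map that is continuous in the $L^\infty$ norm, and $\mathcal D$ is any map from $\R^n$ to functions on $[0,T]$. This covers every method whose computed path is described by $n$ numbers that depend continuously on the datum, whatever the cost of finding them. Our method computes the path
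\begin{equation}\label{eq:numerical-path}
 x_M(0)=0,\qquad x_M(t_n+s)=x_M(t_n)+Y^{(q)}(s,x_M(t_n)),\quad0\le s\le\tau_n,
\end{equation}
where $Y^{(q)}$ belongs to the step that starts from $u^n$.

\begin{theorem}[Optimality]\label{thm:optimal}
Let $d=2$ and $T>0$.
\begin{enumerate}
\item[(i)] For all $n\ge1$,
\[
 e^{-C_T\sqrt n}\le\delta_n(0,T)\le\sup_{\mu\ge0}\delta_n(\mu,T)\le C_Te^{-c_T\sqrt n}.
\]
\item[(ii)] For $\mu=0$ and large $M$, the path \eqref{eq:numerical-path} on $[0,T]$ is described by at most $C_T\log^2M$ numbers, and its error is at most $C_TM^{-c_T}$. It therefore attains the rate in \textup{(i)}.
\item[(iii)] Let $\mu=0$. For all $\omega_0$ in a residual subset of the mean-zero functions in $C(\T^2)$, or in $L^\infty(\T^2)$,
\[
 \limsup_{n\to\infty}\Bigl(\frac{|x^{(n)}(0;\omega_0)|}{(n!)^\sigma}\Bigr)^{1/n}=\infty
 \qquad\text{for every }\sigma<2 .
\]
In particular, the Taylor series of the path at $t=0$ has radius of convergence zero.
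\end{enumerate}
\end{theorem}

Planar flows are also three-dimensional flows, so the Gevrey index $2$ is sharp for $d=3$ as well.

\section{Error analysis}\label{sec:error}

We first introduce norms in which \eqref{eq:fixed} is a contraction for $\tau J\le c_0$. We then show that one step reproduces the exact flow up to a high power of $M^{-1}$. The global error follows from stability estimates for \eqref{eq:NS} itself.

\subsection{Function spaces}

Let $\Delta_0=\chi_1$ and $\Delta_j=\chi_{2^j}-\chi_{2^{j-1}}$ for $j\ge1$. Define
\[
 |f|_0=\sup_j\norm{\Delta_jf}_{L^\infty},\qquad
 \norm f_B=\sup_j2^{j/J}\norm{\Delta_jf}_{L^\infty},\qquad
 \norm f_{\mathcal B}=\sup_{|y|<1/M}\norm{f(\cdot+\mathrm iy)}_B .
\]
The last norm is used for periodic functions holomorphic in the tube $|\operatorname{Im}a|<1/M$. We use Bernstein's inequalities and Bony's decomposition as in \cite[Chapter~2]{BCD}.

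Let $f$ and $e$ be divergence-free and of mean zero, with $\norm{\curl f}_{L^\infty}\le1$ and $|e|_0\le1/M$. By Bernstein's inequalities and \eqref{eq:filter}, there is an absolute constant $\rho_0$ such that
\begin{equation}\label{eq:rho0}
 |\nabla f|_0\le\rho_0,\qquad|\nabla\mathcal F_M(f+e)|_0\le\rho_0,\qquad|\mathcal F_M(f+e)-f|_0\le C/M .
\end{equation}

\begin{lemma}\label{lem:algebra}
Let $\norm\cdot$ denote either $\norm\cdot_B$ or $\norm\cdot_{\mathcal B}$. The operators $\chi_K$ and $\nabla^2\Delta^{-1}$ are bounded in this norm uniformly in $M$, and
\begin{equation}\label{eq:product}
 \norm f_{L^\infty}\le CJ\norm f,\qquad\norm{fg}\le CJ\norm f\norm g .
\end{equation}
If $f$ has mean zero, then $\norm f_{L^\infty}\le C\norm{\nabla f}$. For the norm $\mathcal B$, both $L^\infty$ bounds hold on the whole tube. Moreover,
\begin{equation}\label{eq:truncation}
 \norm{(I-\chi_K)f}_B\le CM^{-10}\norm f_{\mathcal B},\qquad
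 \norm{\nabla U}_{\mathcal B}\le C|\nabla U|_0\quad(U\in X_M).
\end{equation}
\end{lemma}

\begin{proof}
Complex translations commute with products and multipliers, so it suffices to prove the statements before \eqref{eq:truncation} for $B$. The two multipliers are uniformly bounded in $L^\infty$ on each dyadic block. The $L^\infty$ bounds follow from $\sum_j2^{-j/J}\le CJ$ and $\sum_j2^{-j}\le2$.

In Bony's decomposition of $fg$, the two paraproducts contribute at most
\[
 C2^{-j/J}\bigl(\norm f_{L^\infty}\norm g_B+\norm g_{L^\infty}\norm f_B\bigr)
\]
to the $j$th block. The remainder contributes at most
\[
 C\sum_{i\ge j-5}2^{-2i/J}\norm f_B\norm g_B\le CJ2^{-j/J}\norm f_B\norm g_B.
\]
This proves \eqref{eq:product}.

Next, $|\widehat f(k)|\le Ce^{-|k|/M}\norm f_{\mathcal B}$, and $\norm{e^{\mathrm ik\cdot x}}_B\le C|k|$ for $k\ne0$. The first bound in \eqref{eq:truncation} follows from
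\[
 \sum_{|k|>K}|k|e^{-|k|/M}\le CM^4e^{-K/(2M)}\le CM^{-10}.
\]
For $U\in X_M$ only blocks with $2^j\le8M$ occur, and then $2^{j/J}\le C$. The multiplier $e^{-k\cdot y}\chi(k/2M)$ is bounded on $L^\infty$ uniformly for $|y|<1/M$. This gives the second bound.
\end{proof}

\subsection{Consistency}

Define the complex time domains
\[
 \Sigma=\{0<|t|<2\tau,\ |\arg t|<\pi/4\},\qquad
 \Sigma_K=\Sigma\cup\{|t|<2\tau,\ \mu K^2|t|<1\}.
\]

\begin{lemma}\label{lem:local}
There is an absolute constant $c_0>0$ with the following property. Let $U\in X_M$, $\rho=|\nabla U|_0\le\rho_0$, $\tau\le c_0/J$, and $\mu\ge0$. Then the solution $w$ with $w(0)=U$ is smooth on $[0,\tau]$, and $\norm{\nabla w}_{L^\infty}\le CJ$ there. Its Lagrangian velocity $v$ extends holomorphically to $t\in\Sigma$, and
\begin{equation}\label{eq:local}
 \sup_{t\in\Sigma}\norm{\nabla v}_{\mathcal B}\le C\rho,\qquad
 \sup_{0\le t\le\tau}\norm{\nabla(v^{(q)}-v)}_B\le C\rho M^{-10}.
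\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: Contraction.} With either spatial norm, put
\[
 \norm z=\sup_t\norm{\nabla v}+\tau\sup_t\norm{\nabla P},\qquad
 \norm{(G,H)}=\sup_t\norm G+\tau\sup_t\norm{\nabla H}.
\]
The time ranges over a real interval $[0,s]\subset[0,\tau]$, over $\Sigma$, or over $\Sigma_K$. In the complex cases the Fourier coefficients are required to be holomorphic in $t$, and integrals are taken along the segment $[0,t]$. On $\Sigma_K$ we use only functions with frequencies $|k|\le2K$ as arguments of $\mathcal L$.

In all these cases, for mean-zero $f$,
\begin{equation}\label{eq:heat}
 \norm{e^{\mu t\Delta}\Delta_jf}_{L^\infty}\le Ce^{-c\mu|t|4^j}\norm{\Delta_jf}_{L^\infty}.
\end{equation}
Indeed, let $\varphi$ be smooth and supported in an annulus. The inverse Fourier transform of $e^{-\zeta|\xi|^2}\varphi(\xi)$ has $L^1$ norm at most $Ce^{-c|\zeta|}$ if $|\arg\zeta|\le\pi/4$ or $|\zeta|\le16$. We apply this with $\zeta=\mu t4^j$. The block $j=0$ contains finitely many nonzero modes and is immediate.

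Since $\int_0^\infty\mu4^je^{-c\mu s4^j}\dd s\le C$, \eqref{eq:heat} and \eqref{eq:truncation} give
\[
 \norm{z_0}\le C_0\rho,\qquad\norm{\mathcal L(G,H)}\le C\norm{(G,H)}
\]
for all $\mu\ge0$.

Suppose that $\norm z,\norm{z'}\le3C_0\rho_0$ and $\tau J\le1$. Then $\norm{\nabla Y}\le2\tau\norm z$. The matrices $E$ and $A^{\mathsf T}A-I$ are polynomials in $\nabla Y$ without constant term. By \eqref{eq:product}, they have norm at most $C\tau\norm z$, and they change by at most $C\tau\norm{z-z'}$ when $z$ is replaced by $z'$. Applying Lemma~\ref{lem:algebra} to each term of \eqref{eq:G} and \eqref{eq:H}, we obtain
\[
 \norm{\mathcal N(z)-\mathcal N(z')}\le C\tau J\norm{z-z'},\qquad\mathcal N(0)=0 .
\]

Choose $c_0$ small. Then the maps $z\mapsto z_0+\mathcal LQ\mathcal N(z)$ have Lipschitz constant at most $1/4$ on this ball, and they preserve the ball of radius $2C_0\rho$. This holds for $Q=I$ on $\Sigma$, for $Q=\chi_K$ on $\Sigma_K$, for both on real intervals, and for $Q=\mathcal I\chi_K$ on $[0,\tau]$. Let $z$ and $z_K$ be the fixed points in the $\mathcal B$ norm for $Q=I$ on $\Sigma$ and for $Q=\chi_K$ on $\Sigma_K$.

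\smallskip\noindent\emph{Step 2: Identification.} The local smooth solution $w$ yields a solution $\tilde z$ of \eqref{eq:fixed}. Let $N(s)$ be its $B$ norm on $[0,s]$. This function is continuous, and
\[
 N(0)\le C_0\rho+C\tau J\rho^2\le2C_0\rho.
\]
Whenever $N(s)\le3C_0\rho_0$, we have $N(s)\le C_0\rho+N(s)/4$. Hence $N(s)\le2C_0\rho$ as long as $w$ exists. By \eqref{eq:product}, $|A|\le C$ and $\norm{\nabla w}_{L^\infty}\le CJ$, so $w$ continues smoothly up to time $\tau$. Uniqueness of the fixed point in the $B$ norm gives $\tilde z=z$ on $(0,\tau]$. This proves the first bound in \eqref{eq:local}.

\smallskip\noindent\emph{Step 3: Discretization.} We now use the $B$ norm on $[0,\tau]$. By \eqref{eq:truncation},
\[
 \norm{z-z_K}\le\tfrac14\norm{z-z_K}+C\norm{(I-\chi_K)\mathcal N(z)}\le\tfrac14\norm{z-z_K}+C\rho M^{-10}.
\]

For each subinterval of the time mesh, with midpoint $m$ and half-length $h$, the disc $|t-m|<2h$ lies in $\Sigma_K$. For the first subinterval this follows from the choice of $\ell$. For the others, $m=3h$ and $3\sin(\pi/4)>2$. Thus the Taylor polynomial of degree $q$ at $m$ approximates $\chi_K\mathcal N(z_K)$ on the subinterval within $C\rho2^{-q}$. The same bound follows for $(I-\mathcal I)\chi_K\mathcal N(z_K)$. Therefore
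\[
 \norm{z^{(m+1)}-z_K}\le\tfrac14\norm{z^{(m)}-z_K}+C\rho2^{-q}.
\]
Iterating $q$ times and using $2^{-q}\le M^{-10}$ completes the proof.
\end{proof}

\begin{lemma}[Consistency]\label{lem:consistency}
Under the assumptions of Lemma~\ref{lem:local},
\[
 \mathcal M_{\tau,M}(U)=\Pi_Mw(\tau)+r,\qquad r\in X_M,\qquad\norm r_{W^{1,\infty}}\le C\rho M^{-5}.
\]
The estimate persists if each $b_k$ is computed with an error of at most $C\rho M^{-9}$.
\end{lemma}

\begin{proof}
Since $X$ preserves volume, $\widehat w(\tau,k)$ is the mean of $g_k(a)=v(\tau,a)e^{-\mathrm ik\cdot X(\tau,a)}$. In the tube $|\operatorname{Im}a|<1/M$ we have $|v|\le C\rho$ and $|\nabla Y|\le C\tau J\le C$. As $X$ is real for real $a$, it follows that $|\operatorname{Im}X|\le C/M$. Thus $|g_k|\le C\rho$ in the tube for $|k|_\infty<M$.

The mean of $g_k$ over $\mathcal G$ differs from its mean over $\T^d$ by at most
\[
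 \sum_{n\ne0}|\widehat g_k(Kn)|\le C\rho e^{-K/M}\le C\rho M^{-28}.
\]
By \eqref{eq:local}, replacing $(v,Y)$ by $(v^{(q)},Y^{(q)})$ changes $g_k$ on $\mathcal G$ by at most $C\rho M^{-9}$. Summation over $O(M^d)$ modes, with one more factor $M$ for the gradient, proves the claim.
\end{proof}

\subsection{Stability and convergence}

The next lemma is a form of the losing estimates of \cite{BC}.

\begin{lemma}[Stability]\label{lem:stability}
Assume \eqref{eq:assumption}. Let $U=\mathcal F_M(u(s)+e)$, where $e$ is divergence-free, has mean zero, and satisfies $|e|_0\le1/M$. Let $w$ be the solution with $w(0)=U$. Then, for $0\le t\le\min\{c_0/J,T-s\}$,
\[
 |w(t)-u(s+t)|_0\le C/M,\qquad\norm{w(t)-u(s+t)}_{L^\infty}\le CJ/M .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:rho0}, Lemma~\ref{lem:local} applies and $\norm{\nabla w}_{L^\infty}\le CJ$. Shift time so that $s=0$. Put $f=w-u$, $f_j=\Delta_jf$, and $\nu=|f|_0$. Then $\nu(0)\le C/M$, and
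\begin{equation}\label{eq:block}
 \partial_tf_j+w\cdot\nabla f_j-\mu\Delta f_j
 =-\sum_i[\PP\Delta_j,w\cdot\nabla]f_i-\sum_i\PP\Delta_j(f_i\cdot\nabla u).
\end{equation}
The kernel of $\PP\Delta_j$ has $L^1$ norm at most $C$ and first absolute moment at most $C2^{-j}$. We estimate the terms on the right in $L^\infty$.

For $i\le j+3$, the commutator is bounded by $C2^{i-j}J\nu$. If $i\le j-3$, only blocks of $u$ with index within $2$ of $j$ enter the second term, which is therefore at most $C\nu$. If $|i-j|\le3$, only blocks of $u$ with index at most $j+5$ enter, and the bound is $C(j+1)\nu$.

For $i>j+3$ we have $\Delta_jf_i=0$. Both terms are then $\PP\Delta_j\diver$ applied to the tensor product of $f_i$ with $w$ or $u$. In these products $w$ and $u$ may be replaced by $(I-\chi_{2^{i-3}})w$ and $(I-\chi_{2^{i-3}})u$, which are bounded by $CJ2^{-i}$. The two terms are therefore at most $C2^{j-i}J\nu$.

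Altogether, the right-hand side of \eqref{eq:block} is at most $C(J+j)\nu$. For $2^j\le M^2$ we apply the maximum principle to \eqref{eq:block}. For $2^j>M^2$ we use $\norm{f_j}_{L^\infty}\le CJ2^{-j}\le C/M$. This gives
\[
 \nu(t)\le C/M+CJ\int_0^t\nu\dd s ,
\]
and Gronwall's inequality proves the first estimate. The second follows by summing $\min\{C/M,CJ2^{-j}\}$ over $j$.
\end{proof}

For $d=2$ we use the following classical facts \cite{Yud,Chemin,MB}. The norms $\norm u_{L^2}$ and $\norm\omega_{L^p}$ of a solution are nonincreasing. For two solutions with vorticity bounded by $1$, the quantity $y=\norm{u-\tilde u}_{L^2}$ satisfies
\begin{equation}\label{eq:yudovich}
 y'\le C_1y\log(C_2/y),\qquad\norm{u-\tilde u}_{L^\infty}\le Cy^{1/3},
\end{equation}
with absolute constants, which may be increased. The first inequality comes from the energy estimate and $\norm{\nabla u}_{L^p}\le Cp$. The second is the Gagliardo--Nirenberg inequality with $\nabla(u-\tilde u)\in L^4$.

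We also need Osgood's lemma with jumps. Suppose that $y\ge0$ satisfies $y'\le C_1y\log(C_2/y)+\epsilon$ between finitely many jumps. Let $\delta$ be the sum of $y(0)$, $\epsilon T$, and the sizes of the jumps. If $y+\delta\le C_2/e$, then
\begin{equation}\label{eq:osgood}
 y(t)\le C_2(\delta/C_2)^{e^{-C_1t}},\qquad0\le t\le T .
\end{equation}
To see this, add to $y(t)$ the quantity $\epsilon(T-t)$ and the sizes of all later jumps. The resulting function starts at $\delta$ and has no upward jumps. It satisfies the differential inequality with $\epsilon=0$, because $y\log(C_2/y)$ increases on $(0,C_2/e)$.

\begin{proof}[Proof of Theorems~\ref{thm:energy} and \ref{thm:error}]
Suppose that $M_n\ge M_0$ and $\rho_n:=|\nabla u^n|_0\le\rho_0$. Let $w^n$ be the exact solution with initial value $u^n$. Since $\mathcal F_{M_{n+1}}\Pi_{M_n}=\mathcal F_{M_{n+1}}$ on divergence-free mean-zero fields, Lemma~\ref{lem:consistency} gives
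\begin{equation}\label{eq:one-step}
 u^{n+1}=\mathcal F_{M_{n+1}}\bigl(w^n(\tau_n)+r^n\bigr),\qquad\norm{r^n}_{W^{1,\infty}}\le C\rho_nM_n^{-5}.
\end{equation}
Bernstein's inequality gives $\rho_n\le CM_n^{5/2}\norm{u^n}_{L^2}$. By \eqref{eq:filter} and the energy inequality for $w^n$,
\[
 \norm{u^{n+1}}_{L^2}\le(1-M_n^{-1})(1+CM_n^{-5/2})\norm{u^n}_{L^2}\le\norm{u^n}_{L^2}
\]
if $M_0$ is large. It remains to propagate the two conditions on $M_n$ and $\rho_n$, and to bound the error.

\smallskip\noindent\emph{The case $d=2$.} Here
\[
 \rho_n\le C\norm{\curl u^n}_{L^\infty}\le CM^2\norm{\curl u^n}_{L^p}.
\]
The same computation therefore gives $\norm{\curl u^{n+1}}_{L^p}\le\norm{\curl u^n}_{L^p}$. By induction, $\norm{\curl u^n}_{L^\infty}\le1$ and $\rho_n\le\rho_0$ for all $n$.

Let $\tilde u(t)=w^n(t-t_n)$ on $[t_n,t_{n+1})$. By \eqref{eq:filter} and \eqref{eq:one-step}, the initial error and each jump of $\tilde u$ are at most $C/M$ in $L^2$. Their sum is $\delta\le C(1+T)M^{-1}\log M$. If $\delta\le1$, then \eqref{eq:yudovich} and \eqref{eq:osgood} give
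\begin{equation}\label{eq:piecewise-error}
 \sup_{0\le t\le T}\norm{\tilde u(t)-u(t)}_{L^2}\le C(1+T)M^{-\beta}\log M .
\end{equation}
If $\delta>1$, this bound is trivial.

\smallskip\noindent\emph{The case $d=3$.} We prove by induction that, for $t_n\le T$,
\begin{equation}\label{eq:induction}
 u^n=\mathcal F_{M_n}\bigl(u(t_n)+e^n\bigr),\qquad|e^n|_0\le M_n^{-1},\qquad\log M_n\ge e^{-C_1t_n}\log M ,
\end{equation}
with $e^n$ divergence-free and of mean zero. This holds for $n=0$ with $e^0=0$. It implies $M_n\ge M_0$ and, by \eqref{eq:rho0}, $\rho_n\le\rho_0$.

By \eqref{eq:one-step} we may take $e^{n+1}=w^n(\tau_n)-u(t_{n+1})+r^n$. Lemma~\ref{lem:stability} gives $|e^{n+1}|_0\le C_*/M_n$ with an absolute constant $C_*\ge2$. We choose $\Lambda=C_*$, so that $|e^{n+1}|_0\le M_{n+1}^{-1}$. If $M_0\ge\Lambda^2$, then
\[
 \log M_{n+1}=\Bigl(1-\frac{\log\Lambda}{\log M_n}\Bigr)\log M_n\ge e^{-2\tau_n(\log\Lambda)/c_0}\log M_n .
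\]
Taking $C_1\ge2(\log\Lambda)/c_0$ closes the induction. Lemma~\ref{lem:stability} with $t=0$ now gives
\[
 \norm{u^n-u(t_n)}_{L^\infty}\le CM_n^{-1}\log M_n\le CM^{-\beta}\log M .
\]

\smallskip\noindent\emph{Cost.} Since $\tau_n\ge c_0/\log M$, there are at most $CT\log M$ steps. Each has $2q(\ell+1)$ nodes. We have $\ell=O(\log M)$ for $\mu\le1$, and $\ell=O(1)$ for $\mu\le(M\log M)^{-2}$.

At each node, $\chi_K\mathcal N$ is evaluated without aliasing by $O(1)$ FFTs of size $O(K^d)$. The operator $\mathcal I$ and the integrals of polynomials against exponentials cost $O(q^2)$ per mode and subinterval. The $q$ sweeps thus cost $O((\ell+1)K^d\log^3M)$. A nonuniform FFT \cite{DR} evaluates \eqref{eq:remap} within the tolerance of Lemma~\ref{lem:consistency} in $O(K^d\log^dM)$ operations. Summing over the steps gives the stated count.
\end{proof}

\section{Regularity of the particle paths}\label{sec:paths}

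\begin{proof}[Proof of Theorem~\ref{thm:gevrey}]
Fix a path $x$ and a time $t_*\in(0,T]$. For $j\ge2$, let $M=2^j$ and $h_j=\min\{t_*,c_0/j\}$. Let $w_j$ be the solution that equals $\mathcal F_Mu(t_*-h_j)$ at time $t_*-h_j$. Let $x_j$ be its particle path with $x_j(t_*-h_j)=x(t_*-h_j)$.

By Lemma~\ref{lem:local} with $\tau=h_j$, the path $x_j$ extends holomorphically to the disc $D_j=\{|t-t_*|<h_j/2\}$, and $|x_j-x(t_*)|\le C$ there. By Lemma~\ref{lem:stability},
\[
 |x_j'-x'|\le Cj|x_j-x|+Cj2^{-j}\qquad\text{on }[t_*-h_j,t_*].
\]
Gronwall's inequality and Cauchy's estimates give
\begin{equation}\label{eq:path-approximation}
 |x_j-x|\le C2^{-j/2}\ \text{ on }[t_*-h_j,t_*],\qquad
 |x_j^{(m)}|\le C_mh_j^{-m}\ \text{ on }[t_*-h_j/4,t_*],
\end{equation}
where $m\ge1$ and $C_m$ depends only on $m$.

We first check smoothness. For small $h>0$, take $j=\lceil2m\log_2(1/h)\rceil$ in \eqref{eq:path-approximation}. The backward difference of $x$ at $t_*$ of order $m$ and step $h$ is then $O(h^m\log^m(1/h))$, locally uniformly in $t_*$. By the characterization of H\"older spaces through differences \cite[Chapters~2 and 6]{DL}, $x$ is of class $C^{m-1}$ on $(0,T]$. This holds for every $m$.

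For any smooth $f$, with suprema over $[t_*-h,t_*]$,
\[
 |f^{(n)}(t_*)|\le C_n\bigl(h^{-n}\sup|f|+h\sup|f^{(n+1)}|\bigr).
\]
Taking $f=x_j-x$ and $h=2^{-j/(2n+2)}$ shows that $x_j^{(n)}(t_*)\to x^{(n)}(t_*)$ as $j\to\infty$.

The difference $x_{j+1}-x_j$ is holomorphic and bounded by $C$ in $D_{j+1}$. On the left radius of this disc it is bounded by $C2^{-j/2}$. By the two-constants theorem, it is bounded by $C2^{-\kappa j}$ on the circle $|t-t_*|=h_{j+1}/4$, with an absolute constant $\kappa>0$. Cauchy's estimates now give
\[
 |x^{(n)}(t_*)|\le|x_2^{(n)}(t_*)|+\sum_{j\ge2}|(x_{j+1}-x_j)^{(n)}(t_*)|
 \le C^nn!\sum_{j\ge1}2^{-\kappa j}(j+t_*^{-1})^n .
\]
Since $\sum_j2^{-\kappa j}j^n\le C^nn^n$, this proves \eqref{eq:gevrey}. If $d=2$ and $\mu=0$, the solution exists for all real times with the same vorticity bound. We may then move the initial time to $-\infty$, and use $n^n\le e^nn!$.
\end{proof}

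We record a consequence for $d=2$. Suppose that $\omega_0^k\to\omega_0$ in $L^2$, with a uniform bound in $L^\infty$. By \eqref{eq:yudovich}, the velocities converge uniformly on bounded time intervals. Since they are uniformly log-Lipschitz, so do the paths. Theorem~\ref{thm:gevrey} and interpolation then give
\begin{equation}\label{eq:continuity}
 x^{(n)}(t;\omega_0^k)\to x^{(n)}(t;\omega_0),\qquad n\ge0,
\end{equation}
for $t>0$, and for all real $t$ if $\mu=0$.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:optimal}\,\textup{(i)}]
For an integer $m\ge1$, set
\[
 s_0=2^{-m},\qquad s_{i+1}=s_i+\frac c{m+s_i^{-1}} .
\]
If $c$ is small, \eqref{eq:gevrey} shows that the Taylor polynomial of $x$ at $s_i$ of degree $m-1$ has error at most $2^{-m}$ on $[s_i,s_{i+1}]$. On $[0,s_0]$ we have $|x|\le C2^{-m}$.

Each step either adds at least $c/(2m)$ to $s_i$ or multiplies it by at least $1+c/2$. Hence $C(1+T)m$ intervals cover $[s_0,T]$. The resulting $C(1+T)m^2$ Taylor coefficients are continuous in $\omega_0$ by \eqref{eq:continuity}. This proves the bound.
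\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}\,\textup{(ii)}]
For $\mu=0$ we have $\ell=0$, and $x_M$ is a polynomial of degree at most $2q+1$ on each step. It has at most $C_T\log^2M$ coefficients, which depend continuously on $\omega_0$.

Let $\tilde x$ be, on each step, the path of the field $\tilde u$ from \eqref{eq:piecewise-error} that starts at $x_M(t_n)$. By \eqref{eq:local}, $|\tilde x-x_M|\le CM^{-10}$, so each jump of $\tilde x$ is at most $CM^{-10}$. By \eqref{eq:yudovich} and \eqref{eq:piecewise-error}, $\norm{\tilde u-u}_{L^\infty}\le C_TM^{-\beta/4}$. Since $u$ is log-Lipschitz, \eqref{eq:osgood} applies to $|\tilde x-x|$, with $C_2$ depending on $T$. It gives $|\tilde x-x|\le C_TM^{-c_T}$.
\end{proof}

\section{The lower bound}\label{sec:lower}

In this section $d=2$, $\mu=0$, and constants may depend on $T$. On $[-\pi,\pi]^2$, the periodic Biot--Savart kernel $\mathcal K$ differs by a smooth function from
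\[
 \mathcal K_0(y)=\frac{(-y_2,y_1)}{2\pi|y|^2}.
\]
We write $B_r$ for the disc of radius $r$ about the origin.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:optimal}\,\textup{(i)}]
Since $\delta_n$ is nonincreasing, it suffices to consider large $n$. Put $\lambda=\sqrt n$ and $\varepsilon=e^{-\lambda}$. We construct a family of data with more than $n$ parameters, each of which affects the path by at least $e^{-C\lambda}$.

\smallskip\noindent\emph{Step 1: A flow with strain of size $\lambda$.}
Let $Q=(0,\pi)^2$. Choose a smooth function $\bar\omega_0$, odd in each variable, with $0\le\bar\omega_0\le1$ on $Q$ and $|\nabla\bar\omega_0|\le C/\varepsilon$. We require that $\bar\omega_0=0$ within distance $\varepsilon$ of $\partial Q$, and that $\bar\omega_0=1$ at points of $Q$ at distance more than $2\varepsilon$ from $\partial Q$. Let $\bar u$ be the corresponding solution and $\bar X$ its flow.

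The standard estimates \cite{MB}
\[
 \norm{\nabla\bar u}_{L^\infty}\le C\log(2+\norm{\nabla\bar\omega}_{L^\infty}),\qquad
 \frac{\mathrm d}{\mathrm dt}\norm{\nabla\bar\omega}_{L^\infty}\le\norm{\nabla\bar u}_{L^\infty}\norm{\nabla\bar\omega}_{L^\infty}
\]
give $\norm{\nabla\bar u}_{L^\infty}\le C\lambda$ on $[0,T]$. By symmetry, $Q$ is invariant, the origin is fixed, and $\nabla\bar u(t,0)=\operatorname{diag}(\gamma(t),-\gamma(t))$. Consequently $\bar\omega(t)$ vanishes on $B_{2b}$ for some $b=e^{-C\lambda}$. There $\bar u$ is harmonic, so $|\nabla^2\bar u|\le Cb^{-2}$ on $B_b$.

Differentiating the Biot--Savart formula gives
\[
 \gamma(t)=\frac4\pi\int_Q\frac{y_1y_2}{|y|^4}\,\bar\omega(t,y)\dd y+O(1).
\]
On $Q$ the vorticity is nonnegative, and it equals $1$ outside a set of area $C\varepsilon$. Restricting the integral to $|y|\ge\varepsilon^{1/2}$, where the kernel is at most $1/\varepsilon$, gives $\gamma\ge\lambda/\pi-C$. Thus
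\[
 \lambda/4\le\gamma(t)\le C\lambda .
\]
Set $\Gamma(t)=\int_0^t\gamma\dd s$ and $D(t)=\operatorname{diag}(e^{\Gamma(t)},e^{-\Gamma(t)})$.

\smallskip\noindent\emph{Step 2: The linear signal.}
Let $\mathcal P$ be the space of real trigonometric polynomials of period $\Gamma(T)$ and degree at most $n$, with the supremum norm. Its dimension is $2n+1$. Its frequencies satisfy $|\xi|\le2\pi n/\Gamma(T)\le C\lambda$.

Let $\kappa_1$ be a large constant. For $g\in\mathcal P$, define $\Theta_g$ on $\R^2$ by
\[
 \Theta_g\bigl(\pm\varrho(e^{-\sigma},e^{\sigma})\bigr)=\pm g(\sigma),\qquad1<\varrho<2,\quad|\sigma|\le\kappa_1\lambda,
\]
and by zero elsewhere. On its support, $|a|\le3e^{\kappa_1\lambda}$ and $|D(t)a|\ge1$. Put
\[
 S_g(t)=\int\mathcal K_0(-D(t)a)\,\Theta_g(a)\dd a,\qquad
 \zeta_g(t)=\int_0^tD(t)D(s)^{-1}S_g(s)\dd s .
\]
Both depend linearly on $g$. Since $\mathrm da=2\varrho\dd\varrho\dd\sigma$, the first component of $S_g$ is
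\[
 S_{g,1}(t)=\frac2\pi\int_{|\sigma|\le\kappa_1\lambda}f(\Gamma(t)-\sigma)\,g(\sigma)\dd\sigma,
 \qquad f(s)=\frac{e^{-s}}{2\cosh2s}.
\]
We have $0<f(s)\le e^{-|s|}$, and
\[
 \int_\R f(s)e^{-\mathrm i\xi s}\dd s=\frac{\pi}{4\cos(\pi(1+\mathrm i\xi)/4)} .
\]
The modulus of this transform is at least $\frac\pi4e^{-\pi|\xi|/4}$. Comparing Fourier coefficients gives $\norm{f*g}_{L^\infty}\ge e^{-C\lambda}\norm g$ on $\mathcal P$, with $C$ independent of $\kappa_1$.

As $t$ ranges over $[0,T]$, $\Gamma(t)$ ranges over a full period. The part of the convolution with $|\sigma|>\kappa_1\lambda$ is at most $2e^{\Gamma(T)-\kappa_1\lambda}\norm g$. We fix $\kappa_1$ so large that
\[
 \max_{[0,T]}|S_{g,1}|\ge e^{-C\lambda}\norm g .
\]
Also $|S_{g,1}'|\le C\lambda\norm g$. Hence $|S_{g,1}|\ge e^{-C\lambda}\norm g$ on an interval of length $e^{-C\lambda}$, with a larger $C$. Since $(e^{-\Gamma}\zeta_{g,1})'=e^{-\Gamma}S_{g,1}$, we conclude that
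\begin{equation}\label{eq:signal}
 \max_{[0,T]}|\zeta_g|\ge\eta\norm g,\qquad\eta=e^{-C\lambda}.
\end{equation}

\smallskip\noindent\emph{Step 3: The nonlinear flow.}
Let $r=e^{-\kappa_2\lambda}$, with $\kappa_2$ large. We write $Z$ for any factor $e^{C\lambda}$ in which $C$ is independent of $\kappa_2$. For $\norm g\le1$, set
\[
 \omega_0^g=\bar\omega_0+r\,\Theta_g(\cdot/r).
\]
The two terms have mean zero, and their supports are disjoint if $\kappa_2$ is large. Thus $\omega_0^g\in\mathcal Y$. Let $u$ be the solution, $X$ its flow, and $x_g=X(\cdot,0)$. Transporting the two terms separately by $X$ gives $\omega=\omega^1+\omega^2$ and $u=u^1+u^2$.

The $L^p$ norms of $\omega^2$ are conserved. Therefore
\[
 \norm{u^2}_{L^2}\le C\norm{\omega^2}_{L^{4/3}}\le Zr^{5/2},\qquad
 \norm{u^2}_{L^\infty}\le C\norm{\omega^2}_{L^1}^{1/2}\norm{\omega^2}_{L^\infty}^{1/2}\le Zr^2 .
\]
The energy estimate and $\norm{\nabla\bar u}_{L^\infty}\le C\lambda$ give $\norm{u-\bar u}_{L^2}\le Zr^{5/2}$. Hence $\norm{u^1-\bar u}_{L^2}\le Zr^{5/2}$ as well. By \eqref{eq:yudovich} and Gronwall's inequality, $|X-\bar X|\le Zr^{5/6}$.

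For large $\kappa_2$ it follows that $\omega^1(t)$ vanishes on $B_b$, and that particles starting in $|a|\le3re^{\kappa_1\lambda}$ remain in $B_{b/2}$. The field $u^1-\bar u$ is harmonic in $B_b$, so $|u^1-\bar u|\le Zr^{5/2}$ on $B_{b/2}$. For these particles, $|\partial_tX|\le C\lambda|X|+Zr^2$, which gives $|X|\le Z(|a|+r^2)$. Moreover,
\begin{equation}\label{eq:near-origin}
 \partial_tX=\operatorname{diag}(\gamma,-\gamma)X+u^2(t,X)+O\bigl(Z|X|^2+Zr^{5/2}\bigr).
\end{equation}
Therefore $X(t,a)=D(t)a+O(Zr^2)$, and in particular $|x_g|\le Zr^2$.

For $a$ in the support of $\Theta_g$, we obtain
\[
 x_g(t)-X(t,ra)=-rD(t)a+O(Zr^2),\qquad|rD(t)a|\ge r .
\]
Since $|\nabla\mathcal K_0(y)|\le C|y|^{-2}$, the Biot--Savart formula gives
\[
 u^2(t,x_g(t))=r^3\int\mathcal K\bigl(x_g(t)-X(t,ra)\bigr)\Theta_g(a)\dd a=r^2S_g(t)+O(Zr^3).
\]
Inserting this into \eqref{eq:near-origin} with $a=0$ yields $x_g=r^2\zeta_g+O(Zr^{5/2})$. We now fix $\kappa_2$ so large that
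\begin{equation}\label{eq:nonlinear-signal}
 \max_{[0,T]}|x_g-r^2\zeta_g|\le\tfrac12r^2\eta,\qquad\norm g\le1 .
\end{equation}

\smallskip\noindent\emph{Step 4: Conclusion.}
Let $\mathcal E:\mathcal Y\to\R^n$ be continuous. The map $g\mapsto\mathcal E(\omega_0^g)$ is continuous on the unit sphere of $\mathcal P$, which has dimension $2n$. By the Borsuk--Ulam theorem, $\mathcal E(\omega_0^g)=\mathcal E(\omega_0^{-g})$ for some $g$ with $\norm g=1$. By \eqref{eq:signal} and \eqref{eq:nonlinear-signal},
\[
 \max_{[0,T]}|x_g-x_{-g}|\ge r^2\eta .
\]
Any $\mathcal D$ therefore has error at least $r^2\eta/2\ge e^{-C\sqrt n}$ for one of these two data.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}\,\textup{(iii)}]
Let $\mathcal Z$ be either of the two Banach spaces, and put $a_n(\omega_0)=x^{(n)}(0;\omega_0)$. By \eqref{eq:continuity}, $a_n$ is continuous on $\mathcal Z$.

For smooth data, $a_n$ is the value of $(\partial_t+u\cdot\nabla)^{n-1}u$ at $(t,x)=(0,0)$. Eliminating time derivatives by the Euler equations shows that $a_n$ is a homogeneous polynomial of degree $n$ in $\omega_0$. Hence
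\begin{equation}\label{eq:polarization}
 a_n(sh)=s^na_n(h),\qquad n!\,a_n(h)=\sum_{k=0}^n(-1)^{n-k}\binom nk\,a_n(\omega_*+kh).
\end{equation}
Approximating by $\mathcal F_M$ and using \eqref{eq:continuity} extends these identities to bounded $h$ and $\omega_*$.

For $1\le\sigma<2$ and $m\in\mathbb N$, consider the closed set
\[
 \mathcal Z_{m,\sigma}=\{\omega_0\in\mathcal Z:\ |a_n(\omega_0)|\le m^n(n!)^\sigma\text{ for all }n\ge1\}.
\]
Suppose that it contains a closed ball with center $\omega_*$ and radius $\varrho>0$. Applying \eqref{eq:polarization} with $\norm h_{L^\infty}\le\varrho/n$ gives
\[
 |a_n(\omega_0)|\le(2em/\varrho)^n(n!)^\sigma
\]
on the unit ball of $\mathcal Z$. By \eqref{eq:continuity}, the same bound holds on all of $\mathcal Y$.

The class $\mathcal Y$ is invariant under the Euler flow and under translations. Applying the bound to $\omega(t,x(t)+\cdot)$ shows that $|x^{(n)}(t)|\le C^n(n!)^\sigma$ for all $t$ and all $\omega_0\in\mathcal Y$. Taylor polynomials of degree $k-1$ on intervals of length $ck^{1-\sigma}$ then approximate every path on $[0,1]$ within $2^{-k}$. They have $O(k^\sigma)$ coefficients in total, which are continuous in $\omega_0$. Thus
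\[
 \delta_n(0,1)\le Ce^{-cn^{1/\sigma}},
\]
which contradicts (i).

Each $\mathcal Z_{m,\sigma}$ is therefore nowhere dense. The complement of their union over $m$ and rational $\sigma\in[1,2)$ is the required residual set.
\end{proof}

\section{Conclusion}

A bound on the vorticity alone suffices for an energy-decaying method whose error decreases faster than every power of the number of time nodes, uniformly in the viscosity. For planar Euler flows, the optimal error in describing a particle path by $n$ parameters is $\exp(-\Theta(\sqrt n))$, and the method attains it. The same analysis identifies $2$ as the sharp Gevrey index of particle paths in the Yudovich class.

The results are confined to periodic domains, and in three dimensions they are conditional on \eqref{eq:assumption}. Energy decay is proved under the step restriction $\tau\log M\le c_0$. For viscosities above $(M\log M)^{-2}$, the method may use a factor $\log M$ more time nodes than the approximation of the exact paths requires. The filter limits the spatial order to one even for smooth solutions, and we have not addressed the sharpness of the spatial exponent $\beta$. The constants have not been optimized, and no numerical experiments are reported.

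\end{document}
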